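\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate,1]{label={(\roman*)}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\lla}{\langle\!\langle}
\newcommand{\rra}{\rangle\!\rangle}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\KL}{KL}

\begin{document}

\title{Almost every system of equations is unstable in permutations}
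\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A system of equations is stable if permutations that almost satisfy it are close to permutations that satisfy it exactly. Commutation equations are stable, with a polynomial rate. We prove that this behavior is exceptional: for all $m\ge2$ and $k\ge1$, a random system of $k$ long equations in $m$ unknowns is unstable with probability tending to one. We also prove that the fundamental group of every finite-volume hyperbolic $3$-manifold is unstable, and so is, for instance, the equation $X^2Y^2=YX$. In both cases there are permutations of arbitrarily large degree that violate the equations at a bounded number of points, yet remain at constant distance from all solutions, even if any number of points may be added. Moreover, these systems have no tester whose number of queries is independent of the degree. The proof uses iterated random lifts to construct rigid finite actions of groups that have neither Property (T) nor Property $(\tau)$.
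\end{abstract}

\section{Introduction}

We first describe the problem informally. Let $E$ be a finite system of equations whose unknowns range over $\Sym(n)$. Following \cite{GR09}, call $E$ \emph{stable} if permutations that satisfy $E$ at almost all of the $n$ points can be turned into an exact solution by changing a small fraction of their entries, uniformly in $n$. The equation $XY=YX$ is stable \cite{AP15}. Becker and Mosheiff \cite{BM21} proved that it is stable with a polynomial rate, and deduced that commutation can be tested efficiently. They ended by asking which systems admit an efficient tester of any kind.

In this paper we answer that question for a typical system, and the answer is negative. Almost every system is unstable, remains so if we may add points, and has no tester at all, efficient or otherwise. This holds already for one equation, in any number $m\ge2$ of unknowns.

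Stability depends only on the group presented by $E$, and our proof goes through a geometric class of groups. We show that the fundamental groups of hyperbolic $3$-manifolds with totally geodesic boundary are unstable, in a manner that passes to many groups containing them. These include random groups, and the fundamental groups of all hyperbolic $3$-manifolds of finite volume. The latter result is in contrast with dimension two, where surface groups are flexibly stable \cite{LLM}.

Section \ref{subsec:review} recalls the definitions, and Section \ref{subsec:results} states the main theorems. Section \ref{subsec:testing} concerns property testing, and Section \ref{subsec:previous} surveys earlier work.

\subsection{A review of stability in permutations}\label{subsec:review}

Let $S$ be a finite set of unknowns and $\FF_S$ the free group on $S$. An \emph{equation-set} is a finite set $E\subseteq\FF_S$, and it presents the group $\Gamma=\FF_S/\lla E\rra$. An assignment of permutations to the unknowns is the same as a finite $\FF_S$-set $X$, and it is a solution when $X$ is a $\Gamma$-set. Write
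\[
\viol(X)=\left|\{(w,x)\in E\times X\mid wx\ne x\}\right|,
\]
and, for a map $f:X\to Y$ between $\FF_S$-sets,
\[
W(f)=\{(s,x)\in S\times X\mid f(sx)\ne sf(x)\}.
\]

\begin{defn}
The \emph{local defect} of $X$ is $L_E(X)=\viol(X)/|X|$. The \emph{global defect} $G_E(X)$ is the minimum of $|W(f)|/|X|$ over all bijections $f$ from $X$ to $\Gamma$-sets. We say that $E$ and $\Gamma$ are \emph{stable} if $L_E(X_i)\to0$ implies $G_E(X_i)\to0$.
\end{defn}

\emph{Flexible stability} \cite{BL20} is the weaker property in which $f$ may be an injection into a $\Gamma$-set with $(1+o(1))|X|$ points. \emph{Very flexible stability} allows a finite $\Gamma$-set of any size. Let $G_E^\infty(X)$ be the minimum of $|W(f)|/|X|$ over all injections of $X$ into $\Gamma$-sets, finite or infinite. The following property rules out all three forms of stability.

\begin{defn}
We say that $E$ is \emph{strongly unstable} if there are constants $C,\epsilon>0$ and finite $\FF_S$-sets $X_i$ such that
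\[
|X_i|\to\infty,\qquad \viol(X_i)\le C,\qquad G_E^\infty(X_i)\ge\epsilon .
\]
\end{defn}

By Lemma \ref{lem:retract} below, this too depends only on $\Gamma$.

\subsection{Main results}\label{subsec:results}

\begin{thm}\label{thm:random}
Fix $m\ge2$ and $k\ge1$. Let $E$ consist of $k$ independent, uniformly random, cyclically reduced words of length $l$ in $m$ unknowns. With probability tending to $1$ as $l\to\infty$, the equation-set $E$ is strongly unstable. The same holds in Gromov's density model, at every density less than $1/6$.
\end{thm}

\begin{thm}\label{thm:manifolds}
The fundamental group of every complete hyperbolic $3$-manifold of finite volume is strongly unstable.
\end{thm}

\begin{example}
The equation $X^2Y^2=YX$ presents the fundamental group of the Gieseking manifold, and $YXY^{-1}XY=XYX^{-1}YX$ presents the group of the figure-eight knot. Both equations are therefore strongly unstable.
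\end{example}

The two theorems have a common source.

\begin{defn}
A \emph{carpet group} is the fundamental group of a complete orientable hyperbolic $3$-manifold of finite volume, possibly with cusps, whose boundary is nonempty, compact and totally geodesic. A subgroup $\Lambda\le\Gamma$ is a \emph{virtual retract} if it is contained in a finite-index subgroup $\Gamma_0\le\Gamma$ that admits a homomorphism $\Gamma_0\to\Lambda$ fixing $\Lambda$ pointwise.
\end{defn}

The name refers to the limit set, which is a Sierpi\'nski carpet. Both notions are preserved on passing to a finite-index subgroup of $\Lambda$.

\begin{thm}\label{thm:main}
A finitely presented group that has a carpet group as a virtual retract is strongly unstable.
\end{thm}

Theorems \ref{thm:random} and \ref{thm:manifolds} are reduced to Theorem \ref{thm:main} in Section \ref{sec:carpet}. Theorem \ref{thm:main} is proved in Section \ref{sec:main}, and an outline of its proof is given in Section \ref{subsec:plan}.

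\subsection{Application to property testing}\label{subsec:testing}

\begin{defn}[\cite{BLM21}]
An equation-set $E$ is \emph{testable} if for every $\epsilon>0$ there is $q$ with the following property. For every $n$, some randomized algorithm reads at most $q$ entries of the given permutations in $\Sym(n)$ and of their inverses, accepts each solution with probability at least $2/3$, and rejects each $X$ having $G_E(X)\ge\epsilon$ with probability at least $2/3$.
\end{defn}

A stable equation-set is tested by checking the equations at random points. An unstable one may still be testable by other means; for example, every equation-set that presents an amenable group is testable \cite{BLM21}. In our setting no such alternative exists.

\begin{thm}\label{thm:testing}
If $\FF_S/\lla E\rra$ has a carpet group as a virtual retract, then $E$ is not testable. In particular, this applies to the random equation-sets of Theorem \ref{thm:random}, with probability tending to $1$, and to the groups of Theorem \ref{thm:manifolds}.
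\end{thm}

Theorem \ref{thm:testing} is proved in Section \ref{sec:testing}.

\subsection{Previous work}\label{subsec:previous}

Finite groups \cite{GR09}, finitely generated abelian groups \cite{AP15} and polycyclic groups \cite{BLT19} are stable. The quantitative theory began with \cite{BM21}; see \cite{Bra26} for recent work on it. Lazarovich, Levit and Minsky \cite{LLM} proved flexible stability for surface groups.

Instability has been derived from sofic groups that are not residually finite \cite{GR09}, from invariant random subgroups that cannot be approximated by finite actions \cite{BLT19}, and from Property (T) \cite{BL20}. Property $(\tau)$ obstructs testability for groups with infinitely many finite quotients \cite{BLM21}. The closest result to ours is due to Ioana \cite{Ioa20}, who used commuting actions to show that $\FF_2\times\ZZ$ and related products are not very flexibly stable. The groups treated here are residually finite, virtually surject onto $\ZZ$, and do not contain $\FF_2\times\ZZ$. To our knowledge, stability was undecided both for hyperbolic $3$-manifold groups and for random groups with few relators.

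We use several earlier ideas. Viewing a map $X\to Y$ as an almost invariant subset of $X\times Y$, and deleting a point from a rigid action, come from \cite{BL20}. Repeatedly shrinking the boundary of such a subset is in the spirit of Kun's work on Property (T) \cite{Kun16}, and the link between stability and cocycles is developed in \cite{CL}. Building graphs by iterated random lifts, with a separate induction for small subgraphs, is due to Bilu and Linial \cite{BiL06}. Our entropy estimate is modeled on the edge--vertex inequalities for random regular graphs (see \cite{BS18}), and our control of cohomology in a tower imitates the $\lambda$-invariant of Iwasawa theory. The reduction to carpet groups rests on \cite{Ago13,Wis21,KM12,CW14}, and the main proof uses a theorem of Jaikin-Zapirain \cite{JZ24}.

\section{Stability and graphs of actions}

The \emph{action graph} of an $\FF_S$-set $X$ has an edge $(s,x)$ from $x$ to $sx$ for each $s\in S$ and $x\in X$. We write $v(\Theta)$ and $e(\Theta)$ for the numbers of vertices and edges of a graph $\Theta$.

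Cochains of degree $0$, $1$ and $2$ are functions on $X$, $S\times X$ and $E\times X$, respectively. We set $d\beta(s,x)=\beta(sx)-\beta(x)$, and we let $d\alpha(w,x)$ be the signed sum of $\alpha$ along the path that reads $w$ from $x$. If $X$ is a solution, these are the cochains of a covering $K_X$ of the presentation complex $K$.

A $1$-cocycle $\alpha$ on $K_X$ with values in $\ZZ$ or $\ZZ/p$ defines a new solution $X\times\ZZ$ or $X\times\ZZ/p$, by
\[
s(x,z)=(sx,z+\alpha(s,x)).
\]
In the second case we call it a \emph{$p$-lift} of $X$, and we use the same term for the corresponding covering of graphs. The group $\ZZ/p$ acts on a $p$-lift by deck transformations. A subgraph of the base is \emph{balanced} if it lifts isomorphically, that is, if $\alpha$ restricts to a coboundary on it.

We often use the fact that a fixed word in $\lla E\rra$ moves $O(\viol(X))$ points of $X$. This holds because the word is a product of conjugates of relators and their inverses.

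\begin{lem}\label{lem:retract}
Let $\Lambda=\FF_S/\lla E\rra$ be a virtual retract of $\Gamma=\FF_{S'}/\lla E'\rra$. If $E$ is strongly unstable, then so is $E'$.
\end{lem}
\begin{proof}
Let $\varrho:\Gamma_0\to\Lambda$ be the retraction. Choose a representative $\bar q$ of each $q\in\Gamma/\Gamma_0$, with $1$ representing $\Gamma_0$, and put $c(g,q)=\varrho(\overline{gq}^{\,-1}g\bar q)$. For $\gamma\in S'$, fix a word in $\FF_S$ representing $c(\gamma,q)$. Given an $\FF_S$-set $X$, let $\gamma$ act on $\tilde X=(\Gamma/\Gamma_0)\times X$ by moving $q$ to $\gamma q$ and applying this word to $x$.

A word representing $g\in\Gamma$ then acts on the sheet $\{q\}\times X$ through a word representing $c(g,q)$. Hence $\viol(\tilde X)=O(\viol(X))$. Also, a fixed word in $\FF_{S'}$ representing $s\in S$ agrees with $s$ on the sheet $\{\Gamma_0\}\times X$, outside $O(\viol(X))$ points. So an injection $f$ of $\tilde X$ into a $\Gamma$-set restricts to an injection $f_0$ of $X$ into a $\Lambda$-set with $|W(f_0)|=O(|W(f)|+\viol(X))$. The lemma follows.
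\end{proof}

The next lemma will be applied twice, over different fields.

\begin{lem}\label{lem:spread}
Let a finite group $D$ act freely on a finite set $\Omega$, and let $U$ be an invariant linear space of functions on $\Omega$. There is $I\subseteq\Omega$ with $|I|=\dim U$ such that:
\begin{enumerate}
\item No nonzero element of $U$ vanishes on a translate $gI$, $g\in D$.
\item For every multiset $\Xi$ of elements of $\Omega$, some translate $gI$ contains at most $|\Xi|\cdot\dim U/|D|$ of them.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $I$ so that restriction to $I$ is an isomorphism on $U$. Then (i) follows from invariance. Each point lies in $gI$ for at most $|I|$ values of $g$, so (ii) follows by averaging.
\end{proof}

\section{Carpet groups}\label{sec:carpet}

\subsection{Three properties}

Let $\Lambda$ be finitely presented, and let $\varphi:\Lambda\to\ZZ$ be a surjection whose kernel $N$ is free. Fix $t$ with $\varphi(t)=1$. By \cite{BS78}, $\Lambda$ is an HNN extension with stable letter $t$, whose base $B\le N$ and associated subgroups $J,tJt^{-1}\le B$ are finitely generated. This gives an aspherical presentation $\Lambda=\FF_S/\lla E\rra$, in which $S$ consists of $t$ and a basis of $B$.

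\begin{defn}
Such a group $\Lambda$ is \emph{admissible} if it is residually finite and the following hold.
\begin{enumerate}[label=(P\arabic*)]
\item The Euler characteristic $\chi(\Lambda)=1-|S|+|E|$ is negative.
\item For each finitely generated $J'\le N$, the group $J'\cap gJ'g^{-1}$ is cyclic (possibly trivial) whenever $|\varphi(g)|$ is large enough.
\item There is $C_0$ such that for every finitely supported real $1$-cochain $\alpha$ on the Cayley complex of $\Lambda$, some finitely supported $0$-cochain $\beta$ satisfies $\|\alpha-d\beta\|_1\le C_0\|d\alpha\|_1$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:admissible}
Every carpet group has an admissible subgroup of finite index.
\end{prop}
\begin{proof}
Let $M$ be the manifold in question. Its double is hyperbolic of finite volume, and so it virtually fibers over the circle \cite{Ago13,Wis21}. Thus a finite-index subgroup of its fundamental group has the form $\Pi\rtimes\ZZ$, where $\Pi$ is free or a closed surface group. Let $\Lambda$ be the intersection of this subgroup with $\pi_1M$, and replace $M$ by the corresponding finite cover.

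The limit set of $\Lambda$ is not the whole sphere, so $N=\Lambda\cap\Pi$ has infinite index in $\Pi$, and is free. As $\Lambda$ contains a closed surface group, $\Lambda\neq N$, and so $\Lambda/N\cong\ZZ$. The group $\Lambda$ is finitely generated and linear, hence residually finite. Also, $\chi(\Lambda)=\chi(\partial M)/2<0$, which is (P1).

For (P2), we may assume that $J'$ is not cyclic. Finitely generated subgroups of a geometrically finite Kleinian group of infinite covolume are geometrically finite (Thurston; see \cite{Mor84}). Remove from $\HH^3$ a $\Lambda$-invariant family of disjoint open horoballs at the parabolic fixed points. What remains of the convex hull of the limit set of $J'$ is then of the form $J'Q$, with $Q$ compact. If $J'\cap gJ'g^{-1}$ is not cyclic, it contains a loxodromic element, and the axis of this element meets $J'Q\cap gJ'Q$. This confines $g$ to finitely many double cosets $J'gJ'$, on each of which $\varphi$ is constant.

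Property (P3) concerns a complex of finitely generated free $\RR\Lambda$-modules. Homomorphisms between such modules are $\ell^1$-bounded, so (P3) is invariant under chain homotopy equivalence. Indeed, suppose that $\alpha=GF\alpha+dh\alpha+hd\alpha$ for chain maps $F,G$ and a homotopy $h$. If $\beta'$ works for $F\alpha$, then $G\beta'+h\alpha$ works for $\alpha$.

Compactify $M$ by adding a torus at each cusp, and triangulate it. By Poincar\'e--Lefschetz duality, it now suffices to show that each finite $2$-chain $\alpha$ of the pair $(\tilde M,\partial\tilde M)$ is within $O(\|\partial\alpha\|_1)$ of a boundary. All components of $\partial\tilde M$ are planes, so $H_2(\tilde M,\partial\tilde M)=0$. Hence it is enough to fill $\partial\alpha$ by a relative $2$-chain of norm $O(\|\partial\alpha\|_1)$.

Collapse each component of $\partial\tilde M$ to a point. Then $\partial\alpha$ becomes a real cycle in a graph, and so it is a positive combination of loops, without cancellation. Each such loop comes from a closed path in $\tilde M$, with, say, $l$ edges outside $\partial\tilde M$. The group $\Lambda$ is hyperbolic relative to its cusp subgroups. The other boundary subgroups form a malnormal family of convex cocompact subgroups, so $\Lambda$ is hyperbolic relative to the family of all boundary subgroups \cite{Bow12,Osi06b}. Its relative Dehn function is therefore linear \cite{Osi06a}. Relations within a boundary subgroup are filled inside $\partial\tilde M$, so the path bounds a disc with $O(l)$ triangles outside $\partial\tilde M$. This proves (P3).
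\end{proof}

\subsection{Carpet groups as virtual retracts}

The following proposition reduces Theorems \ref{thm:random} and \ref{thm:manifolds} to Theorem \ref{thm:main}.

\begin{prop}
The groups of Theorem \ref{thm:manifolds} have carpet groups as virtual retracts. So do the random groups of Theorem \ref{thm:random}, with probability tending to $1$.
\end{prop}
\begin{proof}
With probability tending to $1$, the random group is hyperbolic and acts geometrically on a CAT(0) cube complex \cite{Wis04,OW11}, and so it is virtually compact special \cite{Ago13}. In such a group, every quasiconvex subgroup has a finite-index subgroup that is a virtual retract \cite{HW08}. Calegari and Wilton \cite{CW14} (see also \cite{Cal20}) proved that a random group, with any fixed positive number of relators or at any density less than $1/2$, contains with probability tending to $1$ a quasiconvex subgroup isomorphic to the fundamental group of a compact hyperbolic $3$-manifold with nonempty totally geodesic boundary. This proves the second claim.

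Now let $M$ be hyperbolic of finite volume. We may pass to finite covers, so assume that $M$ is orientable. Geometrically finite subgroups of $\pi_1M$ are virtual retracts \cite{Ago13,Wis21,CDW12}, and in particular they are separable. By \cite{KM12} in the closed case and \cite{BC15} in the cusped case, $\pi_1M$ contains a convex cocompact subgroup $\Pi$ isomorphic to the fundamental group of a closed orientable surface.

Only finitely many double cosets $\Pi g\Pi$ satisfy $\Pi\cap g\Pi g^{-1}\neq1$. By separability, we may pass to a finite cover whose group contains $\Pi$ and misses the other such double cosets. Then $\Pi$ is malnormal. By \cite{Sco78}, we may also assume that $\Pi$ is carried by an embedded surface $\Sigma$.

Let $M_0$ be a component of $M$ cut along $\Sigma$. It is irreducible and atoroidal, and has incompressible boundary. It contains no essential annulus, because the stabilizers of distinct lifts of $\Sigma$ and of the cusps intersect trivially. By Thurston's hyperbolization theorem \cite{Mor84}, $\pi_1M_0$ is a carpet group. It is not a virtual fiber of $M$, since it contains the geometrically finite closed surface group $\Pi$. By tameness and the covering theorem (see \cite{AFW15}), it is geometrically finite, and hence a virtual retract.
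\end{proof}

\section{Carpet groups are strongly unstable}\label{sec:main}

Throughout this section we fix an admissible group $\Lambda$, together with $\varphi,N,t,B,J$ and the presentation $\FF_S/\lla E\rra$ of Section \ref{sec:carpet}. By Lemma \ref{lem:retract} and Proposition \ref{prop:admissible}, Theorem \ref{thm:main} will follow once we show that $E$ is strongly unstable.

For a finitely generated free factor $A$ of $N$, with a fixed basis, and a $\Lambda$-set $X$, let $G_A(X)$ denote the action graph of $A$ on $X$. Note that every finite subset of $N$ lies in such a free factor.

\subsection{Proof plan}\label{subsec:plan}

We construct large finite $\Lambda$-sets $X$ that are \emph{rigid}: every almost equivariant map out of $X$ is close to an equivariant one. Property (T) would give this for all $X$. Our groups have many actions that are not rigid, so $X$ must be chosen carefully.

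Think of $W(f)$ as a surface along which $X$ is cut. By (P3), a cut that cannot be shrunk must branch a lot. In a random graph, on the other hand, all sets of small density are nearly forests. So we would like $G_A(X)$ to resemble a random graph, for a large free factor $A$. Random permutations do not satisfy the relations of $\Lambda$, but random \emph{lifts} of a solution do, since they are obtained by solving linear equations. We therefore build $X$ by a long sequence of $p$-lifts, for a fixed large prime $p$. There are three tools.

\paragraph*{Tool A (Proposition \ref{prop:toolA}):} At every stage of the sequence, it supplies a random cocycle whose values on the edges of $G_A(X)$ are nearly independent. Subgraphs with many cycles are then unlikely to be balanced.

\paragraph*{Tool B (Proposition \ref{prop:toolB}):} If no subgraph with many cycles is balanced at any stage, then all sets of small density are nearly forests, uniformly along the sequence.

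\paragraph*{Tool C (Proposition \ref{prop:toolC}):} If $X$ is \emph{thin}, a property that follows from the conclusion of Tool B, then almost equivariant maps out of $X$ and its coverings can be corrected.

\medskip
In Section \ref{subsec:tower} we combine Tools A and B to obtain thin actions. In Section \ref{subsec:end} we take one more covering, which violates a single relation over a single point, and use Tool C to show that it cannot be repaired.

\subsection{Tool C: Correcting maps on thin actions}

Let $\mathsf B(R)$ be the ball of radius $R$ in $\Lambda$. Given probability measures $(\mu_x)_{x\in X}$ on $\Lambda$, write
\[
\nabla\mu(s,x)=\sum_{g\in\Lambda}|\mu_{sx}(sg)-\mu_x(g)|.
\]

\begin{defn}
A finite $\Lambda$-set $X$ is \emph{$(\eta,\epsilon,R)$-thin} if for every $m:S\times X\to[0,\infty)$ supported on at most $\epsilon|X|$ edges, there are probability measures $\mu_x$ on $\mathsf B(R)$ with $\sum m\cdot\nabla\mu\le\eta\sum m$.
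\end{defn}

Each orbit of a thin set is thin, with the same parameters.

\begin{prop}\label{prop:toolC}
There is $\eta>0$ such that for all $\epsilon,R>0$ there are $\epsilon_1,C>0$ with the following property. Let $X$ be $(\eta,\epsilon,R)$-thin, and let $X'$ be a finite $\FF_S$-set with an equivariant map to $X$. Let $Y$ be a $\Lambda$-set with a fixed point $*$, and let $f:X'\to Y$ satisfy $|W(f)|\le\epsilon_1|X|$. Then there is $f':X'\to Y$ that differs from $f$ at no more than $C|W(f)|$ points, such that
\[
|W(f')|\le C\viol(X').
\]
\end{prop}
\begin{proof}
Let $r$ be the maximal length of a relator, and put
\[
\eta=\frac1{16(C_0r^3|E|+1)},\qquad\epsilon_1=\frac{\epsilon}{r^2|E|}.
\]
Implied constants may depend on $R$. Write $W=W(f)$. It suffices to find $f'$ that differs from $f$ at $O(|W|)$ points and satisfies
\begin{equation}\label{eq:step}
|W(f')|\le\tfrac12|W|+O(\viol(X')).
\end{equation}
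Indeed, repeating this step decreases $|W|$ geometrically until it is $O(\viol(X'))$.

Let $Z=X'\times Y$, let $u:Z\to\RR$ be the indicator of the graph of $f$, and put $\omega=du$. The $\ell^1$-norm of $\omega$ over an edge of $X'$ is $2$ if the edge is in $W$, and $0$ otherwise.

At most $r|E||W|$ pairs $(w,x)\in E\times X'$ define a path that meets $W$. For each step of each of these paths, add $1$ to a weight $m$ on the corresponding edge of $X$. Then $\sum m\le r^2|E||W|\le\epsilon|X|$. Let $\mu$ be given by thinness, and pull it back to $X'$ and to $Z$.

By (P3) and compactness, there is $R'$ such that for each $1$-cochain $\alpha$ supported on $S\times\mathsf B(R)$, some $\beta$ supported on $\mathsf B(R')$ satisfies
\begin{equation}\label{eq:local}
\|\alpha-d\beta\|_1\le C_0\|d\alpha\|_1+\eta\|\alpha\|_1.
\end{equation}
Put $R''=R+R'+r+1$. Call a point of $X'$ or $Z$ \emph{regular} if it is fixed by all words of length at most $2R''$ that are trivial in $\Lambda$. All but $O(\viol(X'))$ points of $X'$ are regular, and so are all points of $Z$ above them. For regular $z$, the map $g\mapsto gz$ is well defined on $\mathsf B(R'')$. Let $\pi_z$ push cochains forward along this map, by summing over preimages. Define
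\[
\alpha_z(s,g)=\mu_{gz}(g)\,\omega(s,gz)\qquad(g\in\mathsf B(R)),
\]
and $\alpha_z(s,g)=0$ for other $g$. All sums over $z$ below range over regular points. Since the $\mu_x$ are probability measures,
\begin{equation}\label{eq:partition}
\sum_z\|\alpha_z\|_1\le2|W|,\qquad\Big\|\omega-\sum_z\pi_z\alpha_z\Big\|_1=O(\viol(X')).
\end{equation}

We next bound $d\alpha_z(w,g)$. Let $(s_j,g_j)$ be the edges of the path that reads $w$ from $g$. We may assume that this path meets $\mathsf B(R)$. Its image in $Z$ is then closed, so the signed sum of $\omega$ along the image is zero. Subtracting $\mu_{gz}(g)$ times this sum gives
\[
|d\alpha_z(w,g)|\le\Big(\sum_j|\omega(s_j,g_jz)|\Big)\Big(\sum_j|\mu_{s_jg_jz}(s_jg_j)-\mu_{g_jz}(g_j)|\Big).
\]
Fix $w$ and $x\in X'$, and sum over all $(z,g)$ with $gz\in\{x\}\times Y$. Summing the second factor over $g$ gives at most the sum of $\nabla\mu$ along the path of $(w,x)$. Summing the first factor over $Y$ gives at most $2r$, and gives $0$ if that path avoids $W$. Hence
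\begin{equation}\label{eq:curv}
\sum_z\|d\alpha_z\|_1\le2r\sum m\cdot\nabla\mu\le2r^3|E|\,\eta\,|W|.
\end{equation}

Choose $\beta_z$ for $\alpha_z$ as in (\ref{eq:local}), with $\beta_z=0$ when $\alpha_z=0$, and put $u'=u-\sum_z\pi_z\beta_z$. Then $u'(x,\cdot)=u(x,\cdot)$ for all but $O(|W|)$ points $x$. Since $\pi_zd\beta_z=d\pi_z\beta_z$, the bounds (\ref{eq:local})--(\ref{eq:curv}) give
\[
\|du'\|_1\le\tfrac18|W|+O(\viol(X')).
\]

It remains to round $u'$. Replace each $a=u'(x,\cdot)$ by $a_+/\max\{1,\|a_+\|_1\}$, where $a_+$ is the positive part. This operation is $2$-Lipschitz in $\ell^1$. Call the result $u''$. Choose $\xi\in(\frac12,1)$ uniformly at random. Let $f'(x)$ be the unique $y$ with $u''(x,y)>\xi$ if there is one, and $*$ otherwise. If $(s,x)\in W(f')$, then $\xi$ lies between $u''(x,y)$ and $u''(sx,sy)$ for some $y$. So the expectation of $|W(f')|$ is at most $2\|du''\|_1\le4\|du'\|_1$, and some choice of $\xi$ yields (\ref{eq:step}).
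\end{proof}

We now reduce thinness to a property of a single graph. Say that a graph with $n$ vertices is \emph{$(\eta,\epsilon)$-sparse} if its girth is at least $1/\eta$, and each set $T$ of at most $\epsilon n$ vertices spans at most $(1+\eta)|T|$ edges.

\begin{lem}\label{lem:thin}
For every $\eta>0$ there are $\eta'\in(0,1)$, $R$, $c>0$ and a finitely generated free factor $A$ of $N$, containing $B$ and of rank at least $2$, with the following property. If $G_A(X)$ is $(\eta',\epsilon)$-sparse, then $X$ is $(\eta,c\epsilon,R)$-thin.
\end{lem}
\begin{proof}
Assume that $\eta<1$, and let $q=\lceil4/\eta\rceil$. Choose $A$ to contain $s_k=t^{-k}st^k$ for all $s\in S\setminus\{t\}$ and $0\le k<q$. By (P1), $B$ has rank at least $2$, and hence so does $A$. Let $b$ bound the lengths of the $s_k$ in the basis of $A$. Put $\eta'=\eta/(12b)$ and $c=1/(2qb)$.

Let $m$ be a weight supported on at most $c\epsilon|X|$ edges. Define a weight $m'$ on $G_A(X)$ as follows: for each $s\ne t$, $x$ and $k$, add $m(s,x)/q$ to each edge of the path that reads $s_k$ from $t^{-k}x$. Then $\sum m'\le b\sum m$, and the support of $m'$ has at most $\epsilon|X|$ vertices.

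If a connected subgraph $\Theta$ of this support contains a cycle, then $e(\Theta)\ge v(\Theta)\ge1/\eta'$, so its cycle rank is at most $\eta'v(\Theta)+1\le2\eta'e(\Theta)$. Choose a spanning forest of the support greedily, by decreasing weight. The number of omitted edges of weight greater than $\xi$ is the cycle rank of $\{m'>\xi\}$. Integrating over $\xi$, the omitted weight is at most $2\eta'\sum m'$. Now root each tree, and delete the edges whose depth lies in the lightest residue class modulo $\lceil1/\eta'\rceil$. We obtain a rooted forest of depth at most $1/\eta'$, having lost weight at most $3\eta'b\sum m$. Add the other points of $X$ as isolated roots.

Let $a(y)\in A$ be the label of the path to $y$ from its root. Let $\mu_x$ be the distribution of $t^ka(t^{-k}x)$, for uniform $0\le k<q$. These measures lie in a ball of bounded radius $R$, and $\nabla\mu(t,x)\le2/q$. If $s\ne t$ and the path that reads $s_k$ from $t^{-k}x$ lies in the forest, then
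\[
s\cdot t^ka(t^{-k}x)=t^ks_k\,a(t^{-k}x)=t^ka(t^{-k}sx).
\]
Therefore $\sum m\cdot\nabla\mu\le(2/q+6\eta'b)\sum m\le\eta\sum m$.
\end{proof}

\subsection{Tool B: The entropy method for towers}

The point of the next proposition is that $\epsilon$ does not depend on the height of the tower.

\begin{prop}\label{prop:toolB}
Let $p$ be prime, $\eta>0$ and $\Delta,n_0\ge1$. There is $\epsilon>0$ with the following property. Let $G_0$ be a simple graph with $n_0$ vertices and degrees at most $\Delta$, and let $G_{i+1}$ be a $p$-lift of $G_i$ for each $i$. Assume that every balanced subgraph $\Theta$ of every $G_i$ satisfies $e(\Theta)\le(1+\eta/4)v(\Theta)$. Then, for all $k$, each set $T$ of at most $\epsilon v(G_k)$ vertices of $G_k$ spans at most $(1+\eta)|T|$ edges.
\end{prop}
\begin{proof}
Let $T\neq\emptyset$, and let $T'$ be the set of edges that it spans. For a vertex or edge $c$ of $G_i$, $i\le k$, let $m(c)$ be the number of elements of $T\cup T'$ above $c$. We ignore all $c$ with $m(c)=0$. Note that $m(e)\le m(x)$ when $x$ is an endpoint of $e$.

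For $i<k$, let $\nu_c$ be the probability vector $c'\mapsto m(c')/m(c)$ on the $p$ lifts of $c$. Let $\nu_0$ be the uniform vector, and identify the lifts of an edge with the lifts of either endpoint by incidence. With $\KL$ denoting relative entropy, put
\[
u_c=\nu_c-\nu_0,\qquad\kappa(c)=\KL(\nu_c\|\nu_0),\qquad\kappa(e,x)=\KL(\nu_e\|\nu_x).
\]
We claim that there is $C=C(p,\eta)$ such that, on each level $i<k$,
\begin{equation}\label{eq:level}
\sum_em(e)\kappa(e)\le\Big(1+\frac\eta2\Big)\sum_xm(x)\kappa(x)+C\sum_{x\in e}m(e)\kappa(e,x).
\end{equation}
The last sum is over incident pairs.

Choose $\zeta>0$ with $(1+\zeta)(1+\eta/4)/(1-\zeta)\le1+\eta/2$, and let $\gamma=\gamma(p,\zeta)$ be small. Call an edge $e$ \emph{aligned} if $u_e\ne0$ and $\|u_e-u_x\|_2\le\gamma\|u_e\|_2$ for both endpoints $x$. We have $\kappa(e)\le p\|u_e\|_2^2$, and $\|u_e-u_x\|_2^2\le2\kappa(e,x)$ by Pinsker's inequality. So the edges that are not aligned are accounted for by the last term of (\ref{eq:level}), with $C=2p/\gamma^2$.

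The function $\KL(\nu\|\nu_0)/\|\nu-\nu_0\|_2^2$ extends to a continuous positive function on the simplex. Hence, for small $\gamma$, each aligned edge satisfies
\begin{equation}\label{eq:aligned}
m(e)\kappa(e)\le(1+\zeta)\,m(x)\kappa(x)\quad\text{for both endpoints }x.
\end{equation}

Next, let $g\in\RR^{\ZZ/p}$ be a standard Gaussian vector. For each $c$ with $u_c\ne0$, select the lift $c'$ that maximizes $\sum_jg_ju_c(c'+j)$. Since $p$ is prime and $u_c$ is not constant, the $p$ shifts of $u_c$ are distinct, so $c'$ is almost surely unique. The probability that two unit vectors of sum zero lead to different selections is a continuous function of the pair, and it vanishes on the diagonal. By compactness, for small $\gamma$, the selected lift of an aligned edge joins the selected lifts of its endpoints with probability at least $1-\zeta$. The edges for which this happens form a balanced subgraph. Taking expectations, any $v$ vertices span at most $v(1+\eta/4)/(1-\zeta)$ aligned edges. Apply this to the sets $\{x\mid m(x)\kappa(x)>\xi\}$, integrate over $\xi>0$, and use (\ref{eq:aligned}). This proves (\ref{eq:level}).

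Now sum (\ref{eq:level}) over $0\le i<k$. All three sums telescope, leaving sums over $G_0$. With $\delta=|T|/p^k\le\epsilon n_0$, they become
\begin{align*}
\sum_em(e)\log\frac{p^k}{m(e)}&\ge|T'|\log\frac1\delta,\\
\sum_xm(x)\log\frac{p^k}{m(x)}&\le|T|\Big(\log\frac1\delta+\log n_0\Big),\\
\sum_{x\in e}m(e)\log\frac{m(x)}{m(e)}&\le\Delta|T|.
\end{align*}
Thus $|T'|/|T|\le1+\eta/2+O(1/\log(1/\delta))$, and the proposition follows for small $\epsilon$.
\end{proof}

\subsection{Tool A: Nearly independent cocycles}

Fix a finitely generated free factor $A$ of $N$ that contains $B$, and let $\rho\ge2$ be its rank. For $P\le N$, write $P_j=t^jPt^{-j}$. Let $N_{\le j}$ and $N_{\ge j}$ be generated by the groups $B_i$ with $i<j$ and $i\ge j$, respectively. Then $N$ is the fundamental group of a line of groups, with vertex groups $B_i$ and edge groups $J_i$, and
\[
N=N_{\le j}*_{J_j}N_{\ge j}.
\]
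Since $N_{\ge0}$ is free, $J$ lies in a finitely generated free factor $J'$ of $N_{\ge0}$. Then $P=N_{\le0}*_JJ'$ is a free factor of $N$. Fix $a\ge1$ with
\[
N_{\le0}\le P\le N_{\le a},\qquad A\le N_{\le a}\cap N_{\ge-a}.
\]

We first show that distant conjugates of $A$ are nearly independent in homology.

\begin{lem}\label{lem:rank}
For all large $R$, every subgroup $C\le N$ that contains $A$ and an $N$-conjugate of $A_R$ has rank at least $2\rho-1$.
\end{lem}
\begin{proof}
We may assume that $\rank C\le2\rho$. By (P2), there is $c\ge1$ such that $N$-conjugates of $J_j$ and $J_{j+c}$ have cyclic intersection. Let $R\ge(4\rho+1)(a+c)+a$.

By Kurosh's theorem, the nontrivial groups $C\cap gP_jg^{-1}$, $g\in N$, taken up to conjugacy in $C$, form a free factor system of $C$. Assign to this system the sum of $2\rank-1$ over its members. This number lies between $0$ and $4\rho-1$, and it increases strictly when the system does. The systems for $j=k(a+c)$, $1\le k\le4\rho+1$, form an increasing chain. So two consecutive ones, say for $j$ and $j'=j+a+c$, coincide.

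Consider a nontrivial group $C\cap gJ_{j'}g^{-1}$ with $g\in N$. It lies in a conjugate of $P_{j'}$, hence in a conjugate of $P_j$, and hence in a conjugate of $N_{\le j+a}$. In the Bass--Serre tree of the line of groups, it therefore fixes an edge of level $j'$ and preserves a subtree lying below level $j+a$. So it fixes the path between them, which contains an edge of level $j+a$. Thus it is cyclic.

It follows that the splitting $N=N_{\le j'}*_{J_{j'}}N_{\ge j'}$ induces a decomposition of $C$ as a finite graph of finitely generated free groups $C_v$ with cyclic edge groups. We may take $A$ and the conjugate of $A_R$ to lie, up to conjugacy, in two different vertex groups. These have rank at least $\rho$, because they contain rank-$\rho$ free factors of $N$. By Euler characteristic,
\[
\rank C-1=\sum_v(\rank C_v-1)+\#\{\text{trivial edge groups}\}.
\]
Root a spanning tree at a nontrivial vertex group. Each trivial vertex group is then compensated by the edge to its parent. So $\rank C-1\ge2(\rho-1)$.
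\end{proof}

We use two results on $\ell^2$-invariants. A finitely generated subgroup $H$ of a finitely generated free group $F$ is \emph{compressed} if every subgroup containing it has rank at least $\rank H$. Jaikin-Zapirain \cite{JZ24} proved that such a subgroup is \emph{$L^2$-independent}: the Fox Jacobian of a basis of $H$ defines an injective map $\ell^2(F)^{\rank H}\to\ell^2(F)^{\rank F}$. L\"uck's approximation theorem \cite{Luc94} implies that if a matrix over $\ZZ F$ is injective on $\ell^2$, and $F_k$ is a chain of finite-index normal subgroups with trivial intersection, then its kernel over $\QQ[F/F_k]$ has dimension $o([F:F_k])$.

Add the basis of $A$ to the presentation of $\Lambda$, with one defining relation for each new generator. For the rest of this subsection, $K$ denotes the resulting presentation complex. It is aspherical, and $G_A(X)$ is a subgraph of $K_X$.

\begin{lem}\label{lem:luck}
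There is $L\ge1$ with the following property. Let $\Lambda_L=\varphi^{-1}(L\ZZ)$, and let $\Lambda'\le\Lambda_L$ run through a chain of finite-index normal subgroups of $\Lambda$ with trivial intersection. Put $X=\Lambda/\Lambda'$, and let $G^j$ be the part of $G_A(X)$ on which $\varphi\equiv j\pmod L$. Then $\dim H_2(K_X,G^j;\QQ)=o(|X|)$.
\end{lem}
\begin{proof}
Let $R$ be as in Lemma \ref{lem:rank}, and put $L=R+2a$. Let $F$ be a finitely generated free factor of $N$ containing $A$ and $A_R$, and let $s$ be a new letter.

We claim that $A*sA_Rs^{-1}$ is compressed in $F*\langle s\rangle$. Let $C$ contain it, and apply Kurosh's theorem. If $F$ and $sFs^{-1}$ are not conjugate under $C$, then $C$ has a free factor $(C\cap F)*(C\cap sFs^{-1})$, of rank at least $2\rho$. Otherwise, $C$ contains $gs^{-1}$ for some $g\in F$. Then $C\cap F$ is a proper free factor of $C$ that contains $A$ and $gA_Rg^{-1}$, and Lemma \ref{lem:rank} gives $\rank C\ge2\rho$.

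Consider the matrix over $\ZZ F$ that sends a pair $(u,u')$ of $1$-chains, for $A$ and for $A_R$, to $(\partial u,\partial u',\iota u+\iota u')$. Here $\iota$ maps into the $1$-chains of $F$ by the Fox Jacobian. The Fox gradient of $sbs^{-1}$ is $s\nabla b+(1-sbs^{-1})\nabla s$. So if $(u,u')$ is in the $\ell^2$-kernel of this matrix, then $(u,u's^{-1})$ is in the kernel of the Jacobian of $A*sA_Rs^{-1}$. By \cite{JZ24}, the matrix is injective on $\ell^2$.

Let $V=\QQ[\Lambda_L/\Lambda']$ and $\calH=H_1(N;V)$. The homology of a free factor of $N$ injects into $\calH$. As a module over $F$, or over any conjugate of $F$, the space $V$ is a multiple of the regular representation of a finite quotient. L\"uck's theorem now gives
\begin{equation}\label{eq:inter}
\dim\big(H_1(A_i;V)\cap H_1(A_{i+R};V)\big)=o(|X|)\qquad\text{for each fixed }i.
\end{equation}

The deck group permutes the graphs $G^j$ transitively, so we may take $j=0$. Then $H_*(K_X)=H_*(\Lambda_L;V)$ and $H_*(G^0)=H_*(A;V)$. Let $\sigma$ be the action of $t^L$ on $\calH$. Since $N$ is free, the Wang sequence shows that $H_2(\Lambda_L;V)=\ker(\sigma-1)$, and that the kernel of $\calH\to H_1(\Lambda_L;V)$ is the image of $\sigma-1$. By the exact sequence of the pair, $\dim H_2(K_X,G^0;\QQ)$ equals the dimension of
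\[
\{w\in\calH\mid(\sigma-1)w\in H_1(A;V)\}.
\]

Let $\calH_{\le i}$ and $\calH_{\ge i}$ be the images in $\calH$ of the homology of $N_{\le i}$ and $N_{\ge i}$. The map $\sigma$ shifts these indices by $L$. By Mayer--Vietoris, $\calH_{\le i}\cap\calH_{\ge i}$ is the image of $H_1(J_i;V)$, and so it lies in $H_1(A_i;V)$.

Take $w$ as above, so that $(\sigma-1)w\in\calH_{\le a}\cap\calH_{\ge-a}$. If $w\in\calH_{\le b}$, then $w\in\calH_{\le\max\{a,b\}-L}$. If $w\in\calH_{\ge b}$, then $w\in\calH_{\ge\min\{-a,b+L\}}$. Iterating, we get $w\in\calH_{\le a-L}\cap\calH_{\ge-a}$. Since $a-L\le-a$, this space lies in $H_1(A_{a-L};V)\cap H_1(A_{-a};V)$, and (\ref{eq:inter}) applies.
\end{proof}

Lemma \ref{lem:luck} provides the first level of the tower. To control all later levels we use the following invariant. Let $X$ be a finite $\Lambda$-set, $G'$ a subgraph of $K_X$, and $\psi$ an integer $1$-cocycle on $K_X$. Consider the finitely supported cochains on the covering $X\times\ZZ$ defined by $\psi$. The coboundary map, restricted to $1$-cochains that vanish above $G'$, is a matrix over $\ZZ[\lambda^{\pm1}]$, with one row for each $2$-cell of $K_X$. We call a minor \emph{full} if it uses all the rows.

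Fix a prime $p$. Let $\ell(X,G',\psi)\in[0,\infty]$ be the least order of vanishing at $\lambda=1$ of a full minor, reduced modulo $p$. By the Smith normal form, $\ell$ is finite exactly when the cokernel over $\FF_p[\lambda^{\pm1}]$ is finite-dimensional, and it is then the dimension of the $(\lambda-1)$-primary part of the cokernel.

A \emph{random cocycle} on $K_X$ is a combination of a basis of $Z^1(K_X;\ZZ)$, with independent uniform coefficients in $\{0,\dots,p-1\}$.

\begin{lem}\label{lem:iwasawa}
Assume that $\ell(X,G',\psi)\le h<p$. Then:
\begin{enumerate}
\item $\dim H^2(K_X,G';\FF_p)\le h$.
\item A random cocycle $\alpha$ satisfies $\ell(X,G',\alpha)\le h$ with probability at least $1-h/p$.
\item Let $X_1$ be the $p$-lift defined by $\psi$, and $G_1'$ the preimage of $G'$. There is an integer cocycle $\psi_1$ on $K_{X_1}$, independent of $G'$, such that $\ell(X_1,G_1',\psi_1)\le h$.
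\end{enumerate}
\end{lem}
\begin{proof}
For (i), set $\lambda=1$ in the cokernel.

For (ii), take a full minor that attains the order for $\psi$. For a general cocycle $\alpha$, this minor has the form $\sum_k\pm\lambda^{\alpha(z_k)}$, where the $z_k$ are fixed integer $1$-chains. Its coefficient of $(\lambda-1)^j$ is $\sum_k\pm\binom{\alpha(z_k)}j$. For $j\le h<p$, this is a polynomial over $\FF_p$ of degree at most $h$ in the coordinates of $\alpha$. For some such $j$ it does not vanish at $\psi$, so the Schwartz--Zippel lemma applies.

For (iii), the covering $X\times\ZZ$ is also an infinite cyclic covering of $X_1$, with deck generator $\lambda^p$. Let $\psi_1$ be a cocycle that defines it. The cokernel is the same space as before, and $\lambda^p-1=(\lambda-1)^p$, so its primary part is unchanged.
\end{proof}

For $\lambda_0\in\FF_p^\times$, let $V(X,\lambda_0)$ be the space $\FF_p^X$ with the action $(g\beta)(x)=\lambda_0^{\varphi(g)}\beta(g^{-1}x)$. The following proposition yields Tool A.

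\begin{prop}\label{prop:toolA}
Let $\theta\in(0,1)$ and $g_0\ge1$. There is a finite $\Lambda$-set $X_*$, with $G_A(X_*)$ of girth greater than $g_0$, such that for every large prime $p$ there is a class of finite $\Lambda$-sets, called \emph{good}, with the following properties.
\begin{enumerate}
\item Some $p$-lift of $X_*$ is good.
\item If $X$ is good, then the $p$-lift defined by a random cocycle is good with probability at least $1/2$. Each connected subgraph $\Theta$ of $G_A(X)$ is balanced with probability at most $p^{v(\Theta)-(1-\theta)e(\Theta)}$.
\item There is $\lambda_0\in\FF_p^\times$ such that $H^2(\Lambda;V(X,\lambda_0))=0$ for all good $X$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $D=\Lambda_L/\Lambda'$ and $X_*=\Lambda/\Lambda'$ be as in Lemma \ref{lem:luck}. Take $\Lambda'$ so deep that the girth condition holds and $\dim H_2(K_{X_*},G^j;\QQ)\le\theta|D|/2$ for all $j$.

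Regard $\varphi$ as a cocycle on $K_{X_*}$. The covering that it defines is aspherical, and its components have free fundamental groups. So its boundary map $\partial_2$ is injective over $\QQ(\lambda)$. Let $U^j$ be the space of chains in the image of $\partial_2$ that are supported on $G^j$. Specializing to $\lambda=1$ can only enlarge a kernel, so $\dim_{\QQ(\lambda)}U^j\le\theta|D|/2$. The deck group $D$ preserves $U^j$, and acts freely on the edges of $G^j$. Let $I^j$ be given by Lemma \ref{lem:spread}.

Let $\calG$ be the finite family of graphs $G^j\setminus gI^j$, for $j\in\ZZ/L$ and $g\in D$. If $G'\in\calG$, then no nonzero $2$-chain has its boundary supported on $G'$. Hence the matrix of $(X_*,G',\varphi)$ has a nonzero full minor in $\ZZ[\lambda^{\pm1}]$. The order of this minor at $\lambda=1$ is unchanged modulo large primes. So there is $h$ such that, for all large $p$,
\[
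\ell(X_*,G',\varphi)\le h\qquad\text{for all }G'\in\calG.
\]
Assume also that $p\ge2h|\calG|$ and $p>2h/\theta$.

Call $X$ \emph{good} if it is obtained from $X_*$ by a nonempty sequence of $p$-lifts, and carries an integer cocycle $\psi$ with $\ell(X,G'_X,\psi)\le h$ for all $G'\in\calG$. Here $G'_X$ is the preimage of $G'$. Lemma \ref{lem:iwasawa} gives (i) and the first half of (ii).

Let $X$ be good, and let $\Theta\subseteq G_A(X)$ be connected. It lies above a single $G^j$. By Lemma \ref{lem:spread}, there is $G'\in\calG$ such that the set $\Xi$ of edges of $\Theta$ in $G'_X$ has size at least $(1-\theta/2)e(\Theta)$.

The cokernel of the restriction $Z^1(K_X;\ZZ)\to C^1(G'_X;\ZZ)$ embeds in $H^2(K_X,G'_X;\ZZ)$. For finitely generated abelian groups, the dimension modulo $p$ does not increase on passing to a subgroup. Also, $H^2(K_X,G'_X;\ZZ)\otimes\FF_p=H^2(K_X,G'_X;\FF_p)$, since $K_X$ is $2$-dimensional. So, by Lemma \ref{lem:iwasawa}(i), the space $U$ of $\FF_p$-chains on $G'_X$ that annihilate all integer cocycles has dimension at most $h$.

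The space $U$ is invariant under the deck group $\ZZ/p$ of the last lift. By Lemma \ref{lem:spread}, its elements supported on $\Xi$ form a space of dimension at most $h|\Xi|/p\le\theta|\Xi|/2$. Thus the restriction of a random cocycle to $\Theta$ is uniform, modulo $p$, on a space of dimension at least $(1-\theta)e(\Theta)$. There are at most $p^{v(\Theta)}$ coboundaries on $\Theta$, which proves (ii).

Finally, a nonzero full minor for $X_*$ has a bounded number of roots modulo large $p$. So $H^2(\Lambda;V(X_*,\lambda_0))=0$ for some $\lambda_0\in\FF_p^\times$. Suppose that $X_1$ is a $p$-lift of $X$, with deck generator $\tau$. The powers of $\tau-1$ filter $V(X_1,\lambda_0)$ by submodules, with successive quotients isomorphic to $V(X,\lambda_0)$. Part (iii) follows by induction.
\end{proof}

\subsection{Building the tower}\label{subsec:tower}

\begin{prop}\label{prop:tower}
For every $\eta>0$ there are $\epsilon,R>0$, a prime $p$, an element $\lambda_0\in\FF_p^\times$, and arbitrarily large finite transitive $\Lambda$-sets $X$ that are $(\eta,\epsilon,R)$-thin and satisfy $H^2(\Lambda;V(X,\lambda_0))=0$.
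\end{prop}
\begin{proof}
Take $A$ and $\eta'$ from Lemma \ref{lem:thin}. Put
\[
\Delta=2\rank A,\quad\zeta=\eta'/4,\quad\theta=\zeta/8,\quad b=\lceil8/\zeta\rceil,\quad s_i=\lceil2b\Delta/\zeta\rceil+bi.
\]
Then $s_0\ge1/\eta'$ and $s_i\ge b(i+2)$. Apply Proposition \ref{prop:toolA} with $g_0=s_0$, taking $p$ so large that also $p\ge|X_*|$ and $p^{\zeta/8}\ge2^{\Delta+1}$. Let $X_0$ be a good $p$-lift of $X_*$.

We construct good sets $X_i$, each a $p$-lift of the previous one, such that the graphs $G_i=G_A(X_i)$ satisfy:
\begin{enumerate}[label=(\alph*)]
\item Each subgraph of $G_i$ with $v\le s_i$ vertices has at most $(1+\zeta)v$ edges.
\item Each balanced connected subgraph of $G_i$ with $v>s_i$ vertices has fewer than $(1+\zeta/2)v$ edges.
\end{enumerate}
Condition (a) holds for $i=0$, by the girth of $G_0$.

Given $X_i$, choose a random cocycle. A connected subgraph with $v$ vertices is determined by one of its vertices, together with a subset of the half-edges at each vertex in breadth-first order. So there are at most $|X_i|2^{\Delta v}\le p^{i+2}2^{\Delta v}$ such subgraphs. If one of them has $e\ge(1+\zeta/2)v$ edges, then $(1-\theta)e-v\ge\zeta v/4$. Hence (b) fails with probability at most
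\[
p^{i+2}\sum_{v>s_i}2^{\Delta v}p^{-\zeta v/4}\le p^{i+2-\zeta s_i/8}\sum_{v>s_i}2^{-v}\le\frac14 .
\]
We may therefore choose a good lift $X_{i+1}$ for which (b) holds.

We verify (a) for $G_{i+1}$. Let $\Theta$ be a connected subgraph with at most $s_i+b$ vertices, and let $\bar\Theta$ be its image in $G_i$. Suppose first that $v(\bar\Theta)\le s_i$. Let $m(x)$ count the vertices of $\Theta$ above $x$. At most $\min\{m(x),m(y)\}$ edges of $\Theta$ lie above an edge $xy$. Applying (a) to the sets $\{m\ge k\}$, $k\ge1$, and summing, we get $e(\Theta)\le(1+\zeta)v(\Theta)$.

Suppose instead that $v(\bar\Theta)>s_i$. Keep one vertex of $\Theta$ above each vertex of $\bar\Theta$. This discards at most $b$ vertices and $b\Delta$ edges, and the rest projects to a balanced spanning subgraph of $\bar\Theta$. Adding an edge between two different components preserves balance, so we can make this subgraph connected. By (b),
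\[
e(\Theta)\le(1+\zeta/2)v(\Theta)+b\Delta\le(1+\zeta)v(\Theta).
\]
This completes the construction.

By (a) and (b), every balanced subgraph of every $G_i$ satisfies $e\le(1+\eta'/4)v$. By Proposition \ref{prop:toolB}, the graphs $G_i$ are $(\eta',\epsilon')$-sparse, for a fixed $\epsilon'>0$. By Lemma \ref{lem:thin}, the sets $X_i$ are thin, with fixed parameters.

Finally, let $X$ be any orbit in $X_i$. It spans at least $2|X|$ edges of $G_i$, so $|X|>\epsilon'|X_i|$. It inherits thinness, and $V(X,\lambda_0)$ is a direct summand of $V(X_i,\lambda_0)$.
\end{proof}

\subsection{A single violated relation -- proof of the main theorem}\label{subsec:end}

Take $\eta$ from Proposition \ref{prop:toolC}, and let $X$ range over the sets given by Proposition \ref{prop:tower}. Let $\epsilon_1,C$ be the corresponding constants of Proposition \ref{prop:toolC}. From now on, implied constants may depend on $p$, but not on $X$. We add a fixed point $*$ to a target $\Lambda$-set whenever it is needed. The case $X'=X$ of Tool C reads as follows.

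\begin{quote}
\emph{Rigidity.} If $Y$ is a $\Lambda$-set and $f:X\to Y$ satisfies $|W(f)|\le\epsilon_1|X|$, then $f$ agrees with an equivariant map $X\to Y\sqcup\{*\}$ outside $C|W(f)|$ points.
\end{quote}

For $\alpha:S\times X\to\FF_p$, let $X_\alpha$ be the $\FF_S$-set $X\times\FF_p$, with
\[
s(x,z)=\big(sx,\ \lambda_0^{\varphi(s)}z+\alpha(s,x)\big).
\]
A relator $w\in E$ acts on the fiber over $x$ by a translation, which we denote by $d_0\alpha(w,x)$. The linear map $d_0:\FF_p^{S\times X}\to\FF_p^{E\times X}$ has cokernel $H^2(\Lambda;V(X,\lambda_0))=0$, so it is onto. By (P1),
\begin{equation}\label{eq:dimension}
\dim\ker d_0=(|S|-|E|)\,|X|\ge2|X|.
\end{equation}
Call $\alpha$ \emph{trivial} if $X_\alpha\to X$ has an equivariant section $x\mapsto(x,\beta(x))$. Since $\beta$ determines $\alpha$ linearly, the trivial cochains form a space of dimension at most $|X|$.

\begin{lem}\label{lem:bounded}
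There is $\epsilon_2>0$ such that the following holds for all large $X$. Suppose that $d_0\alpha$ has exactly one nonzero entry, and that $G_E^\infty(X_\alpha)<\epsilon_2$. Then $d_0\alpha=d_0\alpha_1$ for some $\alpha_1$ supported on $O(1)$ edges.
\end{lem}
\begin{proof}
Put $\epsilon_2=\min\{\epsilon_1,1/(2C)\}/p$. Let $f$ be an injection of $X_\alpha$ into a $\Lambda$-set, with $|W(f)|\le\epsilon_2p|X|$. Since $\viol(X_\alpha)=p$, Tool C gives a map $f'$ with $|W(f')|=O(1)$ that is injective on at least half of the fibers of $X_\alpha\to X$.

Delete from the action graph of $X$ the $O(1)$ edges below $W(f')$. This leaves $O(1)$ components. Apply rigidity to the indicator of a component, with the trivial action on the target. As $X$ is transitive, each component either has $O(1)$ vertices or misses only $O(1)$ vertices. So some component $\Theta$ contains all but $O(1)$ vertices and edges.

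Choose $x_0\in\Theta$ such that $f'$ is injective on the fiber over $x_0$. Let $\tilde H\le\FF_S$ be the group of labels of loops in $\Theta$ at $x_0$, and let $H$ be its image in $\Lambda$. On this fiber, $f'$ commutes with $\tilde H$. Hence the action of $\tilde H$ on the fiber factors through $H$.

We claim that $H=\Stab_\Lambda(x_0)$. Define $g:X\to\Lambda/H$ by $g(wx_0)=wH$ when $w$ labels a path in $\Theta$ from $x_0$, and arbitrarily outside $\Theta$. Then $|W(g)|=O(1)$. By rigidity, some equivariant map agrees with $g$ at a point of $\Theta$. This map sends $x_0$ to $H$, which proves the claim.

Thus $\Stab_\Lambda(x_0)$ acts on the fiber over $x_0$ by affine maps with linear part $\lambda_0^\varphi$, and this action agrees with that of $\tilde H$. Extend a spanning tree of $\Theta$ to a spanning tree of $X$. Let $\alpha'=\alpha$ on this tree. On every other edge, choose $\alpha'$ so that the fundamental loop of the edge acts in $X_{\alpha'}$ as its image in $\Stab_\Lambda(x_0)$ does. Then $d_0\alpha'=0$, and $\alpha'=\alpha$ on $\Theta$. Take $\alpha_1=\alpha-\alpha'$.
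\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We show that for every large $X$ there is $\alpha$ with $\viol(X_\alpha)=p$ and $G_E^\infty(X_\alpha)\ge\epsilon_2$. Suppose not. Since $d_0$ is onto, Lemma \ref{lem:bounded} gives a linear right inverse $\sigma$ of $d_0$ that sends each standard basis vector to a cochain supported on $O(1)$ edges.

For the indicator $\delta_e$ of an edge, the cochain $\alpha_e=\delta_e-\sigma d_0\delta_e$ lies in $\ker d_0$, and is supported on $O(1)$ edges. So $X_{\alpha_e}$ is a $\Lambda$-set, and its zero section $f:X\to X_{\alpha_e}$ has $|W(f)|=O(1)$. By rigidity, an equivariant map agrees with $f$ at some point. By transitivity, this map is a section. Thus every $\alpha_e$ is trivial.

The cochains $\alpha_e$ span $\ker d_0$, because $1-\sigma d_0$ is a projection onto this kernel. Hence $\dim\ker d_0\le|X|$, contradicting (\ref{eq:dimension}). So $\Lambda$ is strongly unstable, and the theorem follows from Proposition \ref{prop:admissible} and Lemma \ref{lem:retract}.
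\end{proof}

\section{There is no tester}\label{sec:testing}

A tester may use any local statistic of its input. We therefore need assignments that are far from all solutions, but locally resemble solutions of the same size.

\begin{proof}[Proof of Theorem \ref{thm:testing}]
Let $\Gamma$ be the given group. By Proposition \ref{prop:admissible}, some finite-index subgroup $\Gamma_0$ retracts onto an admissible group $\Lambda$. Let $X_i$ be a sequence of the rigid transitive $\Lambda$-sets of Section \ref{subsec:end}, with $|X_i|\to\infty$.

Let $Z_i$ be a $\Gamma$-set of minimal size among those that contain $X_i$ as a $\Lambda$-orbit. Viewing $X_i$ as a $\Gamma_0$-set and inducing it to $\Gamma$ shows that
\[
|X_i|\le|Z_i|\le[\Gamma:\Gamma_0]\cdot|X_i|.
\]
Let $Z_i^-$ be obtained by deleting one point of $Z_i$ from its cycle in each generating permutation.

We claim that the global defects of the $Z_i^-$ are bounded away from $0$ for large $i$. Otherwise, along a subsequence, there are $\Gamma$-sets $Y_i$ with $|Y_i|=|Z_i|-1$, and maps $f_i:X_i\to Y_i$ that are injective outside one point and satisfy $|W(f_i)|=o(|X_i|)$ with respect to the generators of $\Lambda$. By rigidity, there is a $\Lambda$-equivariant map $X_i\to Y_i$ that is injective on more than half of $X_i$. Since $X_i$ is transitive, all nonempty fibers of this map have equal size, so it is injective. This contradicts the minimality of $Z_i$.

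Pass to a subsequence along which, for every radius, the distribution of the edge-labeled ball around a random point of $Z_i$ converges. Fix a number of queries $q$. Take $j$ large, and then $i$ much larger. Let $Y$ be the solution with $|Z_i|-1$ points that consists of copies of $Z_j$ and fewer than $|Z_j|$ fixed points. The distributions of balls of radius $q$ in $Y$ and in $Z_i^-$ are as close as we wish.

Now name the points of either input by a uniformly random bijection. Up to an error that tends to $0$ with the size of the input, an algorithm with $q$ queries sees only randomly named parts of at most $q$ independent random balls of radius $q$ (compare \cite{BLM21}). Its acceptance probabilities on the two inputs therefore differ by less than $1/3$, so it is not a tester.
\end{proof}

\section{Discussion}

We have shown that random groups and hyperbolic $3$-manifold groups are strongly unstable and not testable. Theorems \ref{thm:main} and \ref{thm:testing} apply to other groups as well. For example, for $n\ge3$, an arithmetic lattice of simplest type in $\mathrm{SO}(n,1)$ has a lattice of $\mathrm{SO}(3,1)$ as a virtual retract \cite{BHW11}, and so it is covered by both theorems.

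The property that separates carpet groups from surface groups in our proof is (P3). It fails in the hyperbolic plane, where a long geodesic segment has only two endpoints. This suggests asking whether every residually finite hyperbolic group whose boundary is nonempty, connected and without local cut points is strongly unstable. Tool C uses only (P3), so the main difficulty is to construct thin actions without a free kernel.

Our constants are very small, and we have not tried to estimate them. It would be interesting to find explicit almost-solutions of $X^2Y^2=YX$ that cannot be repaired, or to decide whether congruence actions of arithmetic $3$-manifold groups are thin. The argument also leaves open the corresponding questions for unitary matrices with the Hilbert--Schmidt metric.

Finally, \cite{BM21} asks for a description of the equation-sets that have efficient testers. Theorem \ref{thm:testing} shows that such equation-sets are rare, and it restricts the subgroups of the groups that they present. A complete description remains open.

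\begin{thebibliography}{99}
\small
\bibitem{Ago13} I. Agol, \emph{The virtual Haken conjecture} (with an appendix by I. Agol, D. Groves and J. Manning), Doc. Math. 18 (2013).
\bibitem{AP15} G. Arzhantseva and L. P\u{a}unescu, \emph{Almost commuting permutations are near commuting permutations}, J. Funct. Anal. 269 (2015).
\bibitem{AFW15} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-Manifold Groups}, European Mathematical Society, 2015.
\bibitem{BS18} \'A. Backhausz and B. Szegedy, \emph{On large-girth regular graphs and random processes on trees}, Random Structures Algorithms 53 (2018).
\bibitem{BC15} M. Baker and D. Cooper, \emph{Finite-volume hyperbolic 3-manifolds contain immersed quasi-Fuchsian surfaces}, Algebr. Geom. Topol. 15 (2015).
\bibitem{BL20} O. Becker and A. Lubotzky, \emph{Group stability and Property (T)}, J. Funct. Anal. 278 (2020).
\bibitem{BLM21} O. Becker, A. Lubotzky and J. Mosheiff, \emph{Testability of relations between permutations}, FOCS 2021; and \emph{Testability in group theory}, Israel J. Math. 256 (2023).
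\bibitem{BLT19} O. Becker, A. Lubotzky and A. Thom, \emph{Stability and invariant random subgroups}, Duke Math. J. 168 (2019).
\bibitem{BM21} O. Becker and J. Mosheiff, \emph{Abelian groups are polynomially stable}, Int. Math. Res. Not. 2021, 15574--15632.
\bibitem{BHW11} N. Bergeron, F. Haglund and D. Wise, \emph{Hyperplane sections in arithmetic hyperbolic manifolds}, J. London Math. Soc. 83 (2011).
\bibitem{BS78} R. Bieri and R. Strebel, \emph{Almost finitely presented soluble groups}, Comment. Math. Helv. 53 (1978).
\bibitem{BiL06} Y. Bilu and N. Linial, \emph{Lifts, discrepancy and nearly optimal spectral gap}, Combinatorica 26 (2006).
\bibitem{Bow12} B. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. 22 (2012).
\bibitem{Bra26} H. Bradford, \emph{Groups with arbitrarily poor permutation stability}, arXiv:2604.14903.
\bibitem{Cal20} D. Calegari, \emph{Coxeter groups and random groups}, in What's Next? The Mathematical Legacy of William P. Thurston, Ann. of Math. Stud. 205, 2020.
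\bibitem{CW14} D. Calegari and H. Wilton, \emph{3-manifolds everywhere}, arXiv:1404.7043.
\bibitem{CL} M. Chapman and A. Lubotzky, \emph{Stability of homomorphisms, coverings and cocycles I: Equivalence}, arXiv:2310.17474.
\bibitem{CDW12} E. Chesebro, J. DeBlois and H. Wilton, \emph{Some virtually special hyperbolic 3-manifold groups}, Comment. Math. Helv. 87 (2012).
\bibitem{GR09} L. Glebsky and L. M. Rivera, \emph{Almost solutions of equations in permutations}, Taiwanese J. Math. 13 (2009).
\bibitem{HW08} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).
\bibitem{Ioa20} A. Ioana, \emph{Stability for product groups and property $(\tau)$}, J. Funct. Anal. 279 (2020).
\bibitem{JZ24} A. Jaikin-Zapirain, \emph{Free groups are $L^2$-subgroup rigid}, arXiv:2403.09515.
\bibitem{KM12} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).
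\bibitem{Kun16} G. Kun, \emph{On sofic approximations of Property (T) groups}, arXiv:1606.04471.
\bibitem{LLM} N. Lazarovich, A. Levit and Y. Minsky, \emph{Surface groups are flexibly stable}, arXiv:1901.07182.
\bibitem{Luc94} W. L\"uck, \emph{Approximating $L^2$-invariants by their finite-dimensional analogues}, Geom. Funct. Anal. 4 (1994).
\bibitem{Mor84} J. Morgan, \emph{On Thurston's uniformization theorem for three-dimensional manifolds}, in The Smith Conjecture, Academic Press, 1984.
\bibitem{OW11} Y. Ollivier and D. Wise, \emph{Cubulating random groups at density less than $1/6$}, Trans. Amer. Math. Soc. 363 (2011).
\bibitem{Osi06a} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).
\bibitem{Osi06b} D. Osin, \emph{Elementary subgroups of relatively hyperbolic groups and bounded generation}, Internat. J. Algebra Comput. 16 (2006).
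\bibitem{Sco78} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).
\bibitem{Wis04} D. Wise, \emph{Cubulating small cancellation groups}, Geom. Funct. Anal. 14 (2004).
\bibitem{Wis21} D. Wise, \emph{The Structure of Groups with a Quasiconvex Hierarchy}, Ann. of Math. Stud. 209, 2021.
\end{thebibliography}

\end{document}
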